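\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\lb}{\llbracket}
\newcommand{\rb}{\rrbracket}
\newcommand{\op}[1]{\operatorname{#1}}

\begin{document}
\setlength\parskip{4pt}

\title[Sharp asymptotics at branch point singularities]{Sharp asymptotics at branch point singularities: stationary graphs and stable minimal hypersurfaces of arbitrary multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

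\begin{abstract}
Let $u$ be a $q$-valued $C^{1,\mu}$ function of $n$ variables whose graph is stationary for area, with $q$, $n$ and the codimension arbitrary. We show that at every branch point outside a set of Hausdorff dimension at most $n-3$, the sheets which branch there are asymptotic, modulo their average, to a unique non-zero cylindrical harmonic function. If this function has degree $\alpha$, the error is $O(|X|^{\alpha+\gamma})$ for every $\gamma$ below an explicit number $\gamma_q$. Both $n-3$ and $\gamma_q$ are optimal. This extends a theorem of Krummel and Wickramasekera, which concerns $q=2$, holds at $\mathcal H^{n-2}$-a.e.\ branch point, and has an exponent depending on the point. The result applies to stable minimal hypersurfaces at branch points of any density.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When a tangent cone to a stationary integral varifold is a plane of multiplicity at least two, it carries no information about how the sheets of the varifold separate. The theories of Simon \cite{Sim} and of Naber and Valtorta \cite{NV} start from tangent cones, and so do not describe such branch points. Following Almgren \cite{Alm}, one looks instead at the differences between the sheets and rescales them to unit size. The limits are homogeneous multi-valued harmonic functions, called tangent functions. One then asks at which points the tangent function is unique, and how fast it is approached.

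For stationary two-valued $C^{1,\mu}$ graphs, tangent functions were constructed by Simon and Wickramasekera \cite{SW}. Krummel and Wickramasekera \cite[Theorems A and A$'$]{KW21} proved that at $\mathcal H^{n-2}$-a.e.\ branch point the tangent function is unique and cylindrical, and is approached in $L^2$ at a power rate which depends on the point. Krummel \cite{Kru} obtained further regularity of the branch set where the frequency is constant.

In higher multiplicity, almost everywhere expansions are known for Dirichlet minimizers \cite{KW17}, for area minimizing currents \cite{KW26}, and, by work of Stanbury \cite{Sta}, for $C^1$ harmonic functions. For stationary $C^{1,\mu}$ graphs of any multiplicity, Luchese \cite{Luc1} proved Schauder estimates. Using the stratification of Krummel, Minter and Wickramasekera \cite{KMW}, he deduced that the branch set has dimension at most $n-2$. To our knowledge, uniqueness of tangent functions has not been established for these graphs when there are three or more sheets. The two-valued proof does not carry over: it uses the $C^{1,1}$ regularity of the average, and the fact that a tangent function has no repeated sheets.

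Here we treat every multiplicity. Let $n,q\geq2$, $m\geq1$ and $\mu\in(0,1]$, and let $\Omega\subset\R^n$ be open and connected. Let $u=\sum_{l=1}^q\lb u_l\rb$ be a $C^{1,\mu}$ function from $\Omega$ to the space $\mathcal A_q(\R^m)$ of unordered $q$-tuples, with its usual metric $\G$. We assume that its graph $M$, counted with multiplicity, is a stationary varifold in $\Omega\times\R^m$. Write
\[
u_a=\frac1q\sum_lu_l,\qquad u_s=\sum_l\lb u_l-u_a\rb .
\]
Let $\K_u$ be the set of points at which all $q$ sheets have the same value and the same derivative. The branch set $\mathcal B_u$ is the set of points near which $u$ is not a sum of single-valued $C^1$ functions.

\subsection{Main results}
We call a function $\varphi$ \emph{cylindrical of degree $\alpha$} if, in some orthonormal coordinates,
\[
\varphi(X)=\sum_{l=1}^q\big\lb\op{Re}\big(c_l(x_1+ix_2)^\alpha\big)\big\rb ,
\]
where the $c_l\in\mathbb C^m$ are not all zero and $\sum_l\lb c_l\rb$ is invariant under multiplication by $e^{2\pi i\alpha}$. Then $\alpha$ belongs to the set $\mathbb Q_q$ of fractions with denominator at most $q$. Define
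\[
\gamma_2=1,\qquad 1/\gamma_q=\max\big(\{q\}\cup\{\op{lcm}(j,k):j,k\geq1,\ j+k\leq q\}\big)\quad(q\geq3).
\]
Thus $\gamma_3=1/3$, $\gamma_4=1/4$, $\gamma_5=1/6$, and $\gamma_q\sim4/q^2$ for large $q$. When $n=2$, a set of dimension at most $n-3$ is understood to be empty.

\noindent\textbf{Theorem A.} \emph{Let $u$ be as above, with $u_s\not\equiv0$. There is a set $\mathcal E\subset\K_u$ with $\dim_{\mathcal H}\mathcal E\leq n-3$ such that the following holds. Let $Z\in\K_u\setminus\mathcal E$ and $A_Z=(I+Du_a(Z)^TDu_a(Z))^{1/2}$. There is a unique cylindrical function $\varphi^{(Z)}$, of some degree $\alpha>1$, such that for every $\gamma<\gamma_q$}
\[
\G\big(u_s(Z+X),\varphi^{(Z)}(A_ZX)\big)=O(|X|^{\alpha+\gamma})\qquad\text{as }X\to0 .
\]

The expansion can also be written over the tangent plane. For $q\geq3$ the exponent is unchanged.

\noindent\textbf{Theorem A$'$.} \emph{Let $Z\in\K_u\setminus\mathcal E$ and $P=(Z,u_a(Z))$. Write $M-P$ near the origin as the graph of a $q$-valued function $\widetilde u$ from $T_PM$ to $T_PM^\perp$. There is a unique cylindrical function $\varphi^{(P)}$ of degree $\alpha$ on $T_PM$ such that $\G(\widetilde u_s(X),\varphi^{(P)}(X))=O(|X|^{\alpha+\gamma})$ for every $\gamma<\min\{\gamma_q,1/2\}$.}

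Near an arbitrary point $Z$, the function $u$ splits into pieces, one for each of the distinct pairs $(u_l(Z),Du_l(Z))$. The next result covers all branch points.

\noindent\textbf{Theorem B.} \emph{There is a set $\mathcal E'\subset\Omega$ with $\dim_{\mathcal H}\mathcal E'\leq n-3$ such that, for $Z\in\Omega\setminus\mathcal E'$, each of these pieces either is a multiple of one smooth sheet near $Z$ or has the expansions of Theorems A and A$'$. For each $\gamma\in(0,\gamma_q)$, the set $\mathcal B_u\setminus\mathcal E'$ is covered by countably many $(n-2)$-dimensional $C^{1,\gamma}$ submanifolds.}

On the way we prove two basic facts, for which no center manifold is needed. The first is a hypothesis in the regularity theorems for stationary graphs in \cite{Luc2} and \cite{Sta}.

\noindent\textbf{Theorem C.} \emph{The function $u$ is of class $W^{2,2}_{\rm loc}$. If $u_s$ vanishes to infinite order at one point, then $u_s\equiv0$.}

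Combining Theorem B with the sheeting theorems of \cite{Bel,Luc2,Sta} gives a statement about stable hypersurfaces with no bound on the density.

\noindent\textbf{Theorem D.} \emph{Let $V$ be a stationary integral $n$-varifold in an open subset of $\R^{n+1}$. Suppose that, outside a relatively closed set of locally finite $\mathcal H^{n-2}$-measure, $V$ is a properly immersed two-sided stable minimal hypersurface. Let $\mathcal B$ be the set of points at which some tangent cone is supported on a hyperplane and near which the support of $V$ is not smoothly embedded. Then $\mathcal B$ is countably $(n-2)$-rectifiable. At every $P\in\mathcal B$ outside a set of dimension at most $n-3$, the conclusion of Theorem A$'$ holds with $q$ equal to the density at $P$.}

\begin{remark}
The bound $n-3$ is optimal. By the Cauchy--Kovalevskaya theorem there is a solution $h(x_1,x_2,x_3)=x_1^2+x_2^2-2x_3^2+O(|x|^3)$ of the minimal surface equation near the origin. For $u=\lb h\rb+(q-1)\lb0\rb$, every point of $\{0\}\times\R^{n-3}$ is exceptional. If $q\geq3$ and $m=2$, these become branch points when two of the zero sheets are replaced by $\pm(x_1+ix_2)^{5/2}$. See \cite{FMM} for two-valued graphs whose branch sets have lower strata.
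\end{remark}

\begin{remark}
The number $\gamma_q$ is optimal. In each of the following examples the graph is the product of a complex curve with $\R^{n-2}$, the average is zero, and at every point of $\{z=0\}$ the error is exactly of order $|z|^{\alpha+\gamma_q}$. For $q=2$ take $\pm(z^{3/2}+z^{5/2})$. If $1/\gamma_q=q$ take $\sum_{\xi^q=z}\lb\xi^{q+1}+\xi^{q+2}\rb$. If $1/\gamma_q=\op{lcm}(j,k)>q$ with $j+k\leq q$, choose integers $a>k$ and $b$ with $b/j-a/k=\gamma_q$, and take $\sum_{\xi^k=z}\lb\xi^a\rb+\sum_{\xi^j=z}\lb\xi^b\rb+(q-j-k)\lb0\rb$.
\end{remark}

We do not prove the estimate at the endpoint $\gamma=\gamma_q$. We also do not decide whether tangent functions are unique at points of $\mathcal E$, or whether $\mathcal E$ can be taken closed.

\subsection{The method}
The proof does not use the excess decay lemma of \cite{KW21}. Let $v_Z=(X-Z)\cdot Du_s-\alpha u_s$. We bound the Weiss energy \cite{Wei} at $Z$ by $v_Z$ and the derivatives of $u_s$ along \emph{any} $(n-2)$-plane. For this we combine an identity from \cite{Sim} and \cite[Section 8]{KW21} with Fourier series on circles, as in White's two-dimensional theory \cite{Whi}. Directional derivatives are differences $v_Z-v_{Z'}$, an observation used in \cite{DMSV}. A measure of dimension greater than $n-3$ spans $n-2$ directions at a positive proportion of scales; our proof of this is in the spirit of \cite{HS}. At each such scale the averaged Weiss energy drops by a fixed factor, which gives uniqueness with some power rate.

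To reach $\gamma_q$ we subtract the tangent function and blow up again, as Figalli and Serra \cite{FS} do for the obstacle problem. The difference is defined only outside a cusp about the axis, and the main point is that the cusp contributes a summable error to the frequency. Finiteness of the order of vanishing comes from a Carleman estimate, applied where $u_s$ is so small that the equation is nearly linear; compare \cite{AS}.

\section{Multi-valued function preliminaries}

\subsection{Multi-valued functions}
We use the Sobolev theory of \cite{DS11}. A $q$-valued function $w$ is $C^1$ if it has a continuous jet $Jw=\sum_l\lb(w_l,Dw_l)\rb$ with $\G(w(X+h),\sum_l\lb w_l(X)+Dw_l(X)h\rb)=o(|h|)$ at every $X$. It is $C^{1,\mu}$ if $Jw$ is locally $\mu$-H\"older. Suppose that on an open set $Jw=J'+J''$, where $J'$ and $J''$ are continuous and nowhere have a common atom; we allow $J''$ to be empty. Then $J'$ is the jet of a function of the same class \cite[Section 2.2]{Luc1}, which we call a \emph{piece} of $w$.

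Derivatives are taken sheet by sheet, and products such as $w\cdot\Delta w$ and $|Dw|^2$ are summed over the sheets. We write $B_r=B_r(0)$, and $\|f\|_E=(|E|^{-1}\int_E|f|^2)^{1/2}$ for the root mean square over $E$.

Let $\W$ be the class of $C^1$ functions $w$ with $Jw\in W^{1,2}_{\rm loc}$. By the chain rule, sums over the sheets are single-valued Sobolev functions and can be integrated by parts. On almost every ray from a point, and almost every circle about an axis, $Jw$ has a $W^{1,2}_{\rm loc}$ selection (\cite[Section 1.2]{DS11}, \cite[Lemma 2.4]{Luc1}). On such a circle $w$ is therefore a union of \emph{cycles}: $W^{2,2}$ functions of the angle with period $2\pi j$, where the lengths $j$ add up to $q$.

For $w\in\W$ the Hessians $D^2w_l$ are symmetric. Also $\int D_iF\cdot D_j\phi=\int D_jF\cdot D_i\phi$ whenever the pair $(F,\phi)$ is a bounded $q$-valued $W^{1,2}$ map and $\phi$ has compact support. This is Stokes' theorem for graphs \cite{DS15} together with Lipschitz approximation; see also \cite[Lemmas 3.9 and 3.10]{Luc1}. Hence, for a constant matrix $(a^{ij})$ and such test functions $\phi$ on the sheets of $w$,
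\begin{equation}\label{stokes}
\int a^{ij}D_{ik}w\cdot D_j\phi=\int a^{ij}D_{ij}w\cdot D_k\phi .
\end{equation}

A \emph{Jacobi field} of $w$ is a function $V=\xi\cdot Dw-\lambda w$, where $\xi=\iota X+e$ with $\iota\in\{0,1\}$, $e\in\R^n$ and $\lambda\in\R$. In particular $w$ and $D_kw$ are Jacobi fields. With $f=\Delta w$, \eqref{stokes} gives
\begin{equation}\label{jacobi}
\int DV\cdot D\phi=\int f\cdot\big(\xi\cdot D\phi+((n-2)\iota+\lambda)\phi\big).
\end{equation}

\begin{lemma}\label{Jlemma}
Let $V,V'$ be Jacobi fields of $w\in\W$, let $f=\Delta w$, and let $\chi$ be Lipschitz with compact support. The following hold, with $C$ depending on $n$ and on bounds for $\xi$ and $\lambda$.
\begin{enumerate}
\item[(i)] $\int\chi^2|DV|^2\leq C\int(|D\chi|^2|V|^2+\chi^2|f|^2+\chi^2|f||V|)$.
\item[(ii)] If $r\leq1$ and $s\|f\|_{B_s(Y)}\leq\varepsilon$ for all $s\leq r$, then $\|V\|_{B_s(Y)}\leq\|V\|_{B_r(Y)}+C\varepsilon(1+\log(r/s))$ for all $s\leq r$.
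\item[(iii)] $|\int D\chi\cdot(V\,DV'-V'\,DV)|\leq C\|f\|_{L^2(\op{spt}\chi)}(\|\chi V\|_{W^{1,2}}+\|\chi V'\|_{W^{1,2}})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Taking $\phi=\zeta V$ in \eqref{jacobi}, with $\zeta\geq0$, we get
\[
\int\big(\zeta|DV|^2+D\zeta\cdot D|V|^2\big)\leq C\int\big(\zeta|f|^2+(\zeta+|D\zeta|)|f||V|\big).
\]
The choice $\zeta=\chi^2$ gives (i). The choice $\zeta=(s^2-|X-Y|^2)_+$ shows that $h(s)=\|V\|^2_{B_s(Y)}$ satisfies $sh'\geq-C\varepsilon(h+\varepsilon^2)^{1/2}$, which gives (ii). The integral in (iii) equals $\int DV'\cdot D(\chi V)-\int DV\cdot D(\chi V')$, so (iii) follows from \eqref{jacobi}.
\end{proof}

\subsection{Multi-valued stationary graphs}
Let $g(p)=I+p^Tp$ and $L_p=g^{ij}(p)D_{ij}$, and let $\mathcal F(p)$ be the gradient of $\sqrt{\det g(p)}$. For single-valued $h$, with $p=Dh$, one has the pointwise identity
\begin{equation}\label{mss}
\op{div}\mathcal F(Dh)=\sqrt{\det g(p)}\,(I+pp^T)^{-1}L_ph .
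\end{equation}
In particular $D\mathcal F(p)$ satisfies the strict Legendre--Hadamard condition. From now on $u$ is as in the Introduction, $w=u_s$ and $\K=\K_u$.

\begin{lemma}\label{pieces}
Every piece $u'$ of $u$ satisfies $\op{div}\sum_l\mathcal F(Du'_l)=0$ weakly.
\end{lemma}

\begin{proof}
It is enough to treat, near a point $Z$, the pieces given by the distinct atoms of $Ju(Z)$. Let $N$ be the closed set on which two of them share a value. Off $N$ their graphs are disjoint, and vertical variations give the equation for each.

Suppose that two of these pieces, $u'$ and $u''$, have the same value at $Z$. Then their derivatives at $Z$ differ. So there are unit vectors $e,e'$ such that the numbers $e'\cdot(u'_l-u''_k)$, arranged in increasing order, are Lipschitz functions whose derivatives in the direction $e$ have a positive lower bound near $Z$. Hence $N$ lies locally in finitely many Lipschitz hypersurfaces. Such hypersurfaces are removable for continuous divergence-free fields.
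\end{proof}

The truncation in the next proof goes back to \cite{SW}. The corresponding result for harmonic functions is in \cite{Luc1,Sta}.

\begin{theorem}\label{W22}
We have $u\in\W$, and $g^{ij}(Du_l)D_{ij}u_l=0$ a.e.\ for every $l$.
\end{theorem}

\begin{proof}
We argue by induction on $q\geq1$, using only the conclusion of Lemma~\ref{pieces}, which is inherited by pieces. Near a point outside $\K$, $u$ is a sum of pieces with fewer sheets. So the result holds in $\Omega\setminus\K$, which is empty if $q=1$.

Let $Z\in\K$ and $p=Du_a(Z)$, and let $B\Subset\Omega$ be a ball about $Z$ on which $|Du-p|\leq\kappa$, where $\kappa$ is small. In $B\setminus\K$ we have $L_pu_l=(g^{ij}(p)-g^{ij}(Du_l))D_{ij}u_l$, and so
\begin{equation}\label{pointwise}
|L_pu|\leq C|Du-p||D^2u|,\qquad|L_pw|\leq C\big(|Du-p||D^2w|+|Dw||D^2u|\big).
\end{equation}
Apply \eqref{stokes} to $u$, with $a^{ij}=g^{ij}(p)$ and $\phi=\chi^2(D_ku-p_k)$, and sum over $k$. For small $\kappa$ this gives
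\begin{equation}\label{stability}
\int\chi^2|D^2u|^2\leq C\int|Du-p|^2|D\chi|^2
\end{equation}
for every bounded $\chi\in W^{1,2}$ with compact support in $B\setminus\K$.

Fix $\zeta\in C_c^\infty(B)$, and put $F=Dw$ and $E(\delta)=\int_{\{|F|>\delta\}}\zeta^2|DF|^2$ for $0<\delta<1$. The set $\{|F|>\delta\}$ is at distance at least $c\delta^{1/\mu}$ from $\K$, so $E(\delta)=O(\delta^{-2/\mu})$ by \eqref{stability}. Let $T=(1-\delta/|F|)_+F$. On $\{|F|>\delta\}$ we have $|T|\leq\kappa$, $|DT|\leq C|DF|$ and
\[
a^{ij}D_iF\cdot D_jT=\Big(1-\frac\delta{|F|}\Big)a^{ij}D_iF\cdot D_jF+\frac\delta{|F|}\,a^{ij}D_i|F|\,D_j|F| .
\]
Now \eqref{stokes} for $w$ with $\phi=\zeta^2T_k$, together with \eqref{pointwise}, gives
\[
E(2\delta)\leq C\kappa E(\delta)+C\kappa\int|D\zeta|^2+\frac C\kappa\int_{\{|F|>\delta\}}\zeta^2|F|^2|D^2u|^2 .
\]
Estimating the last integral by \eqref{stability} with $\chi=\zeta(2|F|-\delta)_+$, we find
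\[
E(2\delta)\leq C\kappa\Big(E(\delta/2)+\int|D\zeta|^2\Big),
\]
with $C$ independent of $\kappa$, $\zeta$ and $\delta$. Choose $\kappa$ so that $C\kappa\leq\frac12\cdot4^{-2/\mu}$. Iterating, and using $E(\delta)=O(\delta^{-2/\mu})$, we get $E(\delta)\leq\int|D\zeta|^2$ for all $\delta$. Since $Jw$ is continuous and vanishes on $\K$, it follows that $w\in\W$ in $B$.

The increment of $\sum_l\mathcal F(Du_l)$ between $X$ and $X+h$ equals $q\,D\mathcal F(p)[Du_a(X+h)-Du_a(X)]$, up to an error of at most
\[
C\kappa|Du_a(X+h)-Du_a(X)|+C\,\G(Dw(X+h),Dw(X)).
\]
By Lemma~\ref{pieces} and G\aa rding's inequality, the difference quotient method gives $u_a\in W^{2,2}_{\rm loc}(B)$. Hence $u\in\W$. Finally $D^2w=0$ a.e.\ on $\K$, so there the equation follows from Lemma~\ref{pieces} and \eqref{mss}.
\end{proof}

\subsection{Local estimates}
Until Section~\ref{sec:proofs} we use only that $u\in\W\cap C^{1,\mu}$ and that $a^{ij}(Du_l)D_{ij}u_l=0$ for a smooth positive definite $a(p)$. These properties pass to pieces. They are also preserved by affine changes of $X$ and by dilations of the graph, and we continue to write $L_p=a^{ij}(p)D_{ij}$. Inequalities \eqref{pointwise} and \eqref{stability} now hold across $\K$, for any constant $p$ such that $|Du-p|$ is small.

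For $Z\in\K$, \emph{coordinates adapted to $Z$} are given by $X\mapsto A_Z(X-Z)$ followed by any rotation. In these coordinates $Z=0$ and $L_{p_0}=\Delta$, where $p_0=Du_a(0)$. After a dilation we may assume that
\begin{equation}\label{small}
u\text{ is defined on }B_2,\qquad\sup_{B_2}|Du-p_0|+[Du]_{\mu,B_2}\leq\kappa ,
\end{equation}
with $\kappa$ as small as we wish. We assume this in the next two lemmas. Their constants are independent of $\kappa$.

\begin{lemma}\label{local}
Let $B_s(Y)\subset B_2$, and suppose that $\omega=\sup_{B_s(Y)}|Du-p|$ is small. Then
\begin{gather*}
s\|Dw\|_{B_{s/2}(Y)}\leq C\|w\|_{B_s(Y)},\qquad s\|D^2w\|_{B_{s/2}(Y)}\leq C\|Dw\|_{B_s(Y)},\\
s\|L_pw\|_{B_{s/2}(Y)}\leq C\omega\|Dw\|_{B_s(Y)},\qquad s\|L_pu_a\|_{B_{s/2}(Y)}\leq C\omega^2 .
\end{gather*}
\end{lemma}

\begin{proof}
Let $\zeta$ be supported in $B_s(Y)$, and let $\|\cdot\|$ be the $L^2$ norm. By \eqref{pointwise}, and \eqref{stability} with $\chi=\zeta|Dw|$, we have $\|\zeta L_pw\|\leq C\omega(\|\zeta D^2w\|+\||D\zeta|Dw\|)$. By \eqref{stokes} with $\phi=\zeta^2D_kw$, we have $\|\zeta D^2w\|\leq C(\|\zeta L_pw\|+\||D\zeta|Dw\|)$. These give the second and third estimates. Using them with $\zeta^2$ in place of $\zeta$, and integrating by parts, we get $\|\zeta Dw\|^2\leq C\|w\|\,\|\zeta|D\zeta|Dw\|$, which gives the first. The fourth follows from \eqref{pointwise} and \eqref{stability}.
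\end{proof}

\begin{lemma}\label{average}
For $Y\in B_1$ and $s\leq1$ put $\omega(s)=\sup_{B_s(Y)}|Du-Du_a(Y)|$ and $\bar\omega(s)=\op{osc}_{B_s(Y)}Du_a$.
\begin{enumerate}
\item[(i)] $\bar\omega(\theta s)\leq C\theta\bar\omega(s)+C\omega(s)^2|\log\omega(s)|$ for $\theta\leq1/4$.
\item[(ii)] Let $0<\gamma<1$ and let $\kappa$ be small depending on $\gamma$. If $\sup_{B_s(Y)}|Dw|\leq Ks^\gamma$ for $s_0\leq s\leq1$, then $\omega(s)\leq C(K+\kappa)s^\gamma$ for these $s$.
\item[(iii)] If $\sup_{B_s(Y)}|Dw|\leq64\kappa s$ for $s_0\leq s\leq1$, then $\omega(s)\leq C\kappa s$ for these $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p=Du_a(Y)$ and $\omega=\omega(s)$, which we may take to be positive. Let $U$ be the mollification of $u_a$ at scale $t_0=s\omega^{2/\mu}$. On $B_{s/2}(Y)$ we have $|DU-Du_a|\leq C\omega^2$. By Lemma~\ref{local}, $t\|L_pU\|_{B_t(X)}\leq C\omega^2\min\{1,t/t_0\}$ for $X\in B_{s/2}(Y)$ and $t\leq s/8$. Subtract from $U$ the convolution of $1_{B_{s/2}(Y)}L_pU$ with the fundamental solution of $L_p$. Summing over dyadic $t$, we see that the result $h_s$ satisfies
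\[
L_ph_s=0,\qquad|Du_a-Dh_s|\leq C\omega^2|\log\omega|\qquad\text{in }B_{s/2}(Y).
\]
Interior estimates for $h_s$ give (i). Since $\omega\leq C\bar\omega+\sup|Dw|$ and $\omega\leq C\kappa$, iterating (i) gives (ii).

For (iii), apply (ii) with $\gamma=3/4$ to get $\omega^2|\log\omega|\leq C\kappa s^{9/8}$. Thus $|D^2h_s-D^2h_{s/2}|\leq C\kappa s^{1/8}$ on $B_{s/8}(Y)$ for $s\geq2s_0$. Summing over dyadic scales gives $|D^2h_s|\leq C\kappa$ on $B_{s/4}(Y)$ for dyadic $s\geq s_0$, and (iii) follows.
\end{proof}

\section{Finiteness of the order of vanishing}

We need a Carleman estimate of the classical type \cite{AKS}. We give a proof which is valid for multi-valued functions.

\begin{lemma}\label{carleman}
Let $R\leq1$, and let $A$ be a symmetric matrix field on $B_R$ with $A(0)=I$ and $\op{Lip}A\leq\varepsilon$. Put $r=|X|$ and $\Phi=(1+r^{-\mu})^{1/\mu}$. If $\varepsilon$ is small and $\tau$ is large, depending on $n$ and $\mu$, then every $W\in\W$ with compact support in $B_R\setminus\{0\}$ satisfies
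\[
\tau\int\Phi^{2\tau}r^{\mu-n}\big(\tau^2|W|^2+r^2|DW|^2\big)\leq C\int\Phi^{2\tau}r^{4-n}|A^{ij}D_{ij}W|^2 .
\]
\end{lemma}

\begin{proof}
Dividing $A$ by the $C\varepsilon$-Lipschitz function $X\cdot AX/r^2$, we may assume that $\xi=AX$ satisfies $\xi\cdot X=r^2$. Note that $D\xi=I+O(\varepsilon r)$. First order terms can be absorbed, so we may replace $A^{ij}D_{ij}$ by $L=\op{div}(AD\,\cdot\,)$. Put $b=1+r^\mu$, $\lambda=\tau/b$ and $F=\Phi^\tau W$. Since $r\Phi'/\Phi=-1/b$,
\[
\Phi^\tau LW=LF+2\lambda r^{-2}\xi\cdot DF+r^{-2}\big(\lambda^2+(n-2)\lambda\big)F+O(\tau r^{\mu-2})F .
\]
Multiply by $2br^{2-n}\xi\cdot DF$ and integrate. After integration by parts, the first three terms give, respectively,
\begin{gather*}
\int r^{-n}\Big(\big(\mu r^\mu+O(\varepsilon r)\big)r^2|DF|^2+O(1)|\xi\cdot DF|^2\Big),\qquad4\tau\int r^{-n}|\xi\cdot DF|^2,\\
\tau^2\int r^{-n}\big(\mu r^\mu b^{-2}+O(\varepsilon r)\big)|F|^2 .
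\end{gather*}
The fourth term is at most $\int r^{-n}(\tau|\xi\cdot DF|^2+C\tau r^{2\mu}|F|^2)$ in absolute value. The left side is at most $\int r^{-n}(\tau|\xi\cdot DF|^2+C\tau^{-1}r^4|\Phi^\tau LW|^2)$. Since $\Phi^\tau r|DW|\leq r|DF|+\tau|F|$, the lemma follows.
\end{proof}

\begin{theorem}\label{UC}
If $Z\in\K$ and $\|w\|_{B_r(Z)}=O(r^N)$ for every $N$, then $w=0$ near $Z$.
\end{theorem}

\begin{proof}
Use adapted coordinates and assume \eqref{small}. We shall choose first a large number $\tau_0$ and then $\kappa$. Constants $C$ are independent of both, and of $k$. Let $R_k=\frac12+2^{-k-1}$ and $d_k=2^{-k-5}$, so that $R_{k+1}=R_k-8d_k$. It suffices to prove that for every $k\geq0$
\begin{equation}\label{UCclaim}
|Dw|\leq\kappa4^{-k}\quad\text{on }B_{R_k}.
\end{equation}
This is true for $k=0$. Suppose that it holds for all indices up to $k$.

Let $s_0=4^{-k}/32$ and $Y\in B_{R_k-d_k}$. The ball $B_s(Y)$ lies in $B_{R_k}$ if $s\leq d_k$, and in $B_{1/2+16s}$ otherwise. So the inductive hypothesis gives $\sup_{B_s(Y)}|Dw|\leq64\kappa s$ for $s_0\leq s\leq1$. Let $p(X)$ be the mollification of $Du_a$ at scale $s_0$, plus the constant which makes $p(0)=p_0$. By Lemma~\ref{average}(iii), on $B_{R_k-d_k}$ we have
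\[
|Dp|\leq C\kappa,\qquad|Du-p|\leq C\kappa\min\{4^{-k},r^\mu\}\leq C\kappa2^{-k}r^{\mu/2}.
\]

Apply Lemma~\ref{carleman} with $A=a(p(X))$, $\tau=\tau_04^k$ and $W=\zeta w$. Here $\zeta$ is a standard cut-off function, equal to $1$ on $B'=B_{R_k-3d_k}$ and supported in $B_{R_k-2d_k}$. By the infinite order vanishing and Lemma~\ref{local}, no cut-off at the origin is needed and all the integrals are finite.

Cover $B'\setminus\{0\}$ by balls $B_{s/4}(Y)$, with $Y\in B'$ and $s=|Y|/\tau$, such that the balls $B_s(Y)$ have bounded overlap. On each $B_s(Y)$ the weight $\Phi^\tau$ varies by a bounded factor. Lemma~\ref{local}, with the constant matrix $p(Y)$, gives
\[
\|A^{ij}D_{ij}w\|_{B_{s/4}(Y)}\leq C\kappa2^{-k}|Y|^{\mu/2}s^{-2}\|w\|_{B_s(Y)} .
\]
Hence the contribution of $B'$ to the right side of the Carleman estimate is at most
\[
C\kappa^2\tau_0\,\tau^3\int_{B_{R_k-2d_k}}\Phi^{2\tau}r^{\mu-n}|w|^2 .
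\]
If $C\kappa^2\tau_0\leq1/2$, the part of this integral over $B'$ is absorbed by the left side. All remaining terms are supported outside $B'$. Since $\|w\|_{W^{2,2}(B_1)}\leq C\kappa$, they add up to at most $C\kappa^2\tau^3\Phi(R_k-3d_k)^{2\tau}$. As $(\log\Phi)'\leq-1/2$, we conclude that
\[
\|w\|_{L^2(B_{R_k-4d_k})}\leq C\kappa\exp(-\tau_02^{k-6}).
\]
For $Y\in B_{R_{k+1}}$ and $s\leq d_k$, Lemma~\ref{local} and \eqref{small} now give
\[
|Dw(Y)|\leq C\kappa\big(s^\mu+s^{-1-n/2}\exp(-\tau_02^{k-6})\big).
\]
Take $s=c4^{-k/\mu}$ with $c$ small, and then $\tau_0$ large, both independent of $k$. This proves \eqref{UCclaim} for $k+1$.
\end{proof}

\section{The frequency and the doubling condition}\label{sec:frequency}

Let $\K^*$ be the set of points of $\K$ which are not interior to $\K$. Fix $Z\in\K^*$ and use adapted coordinates. By Theorem~\ref{UC}, the \emph{order}
\[
\alpha=\alpha(Z)=\liminf_{r\to0}\frac{\log\|w\|_{B_r}}{\log r}
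\]
is finite, and clearly $\alpha\geq1+\mu$. Put
\[
f=\Delta w,\qquad\partial=X\cdot D,\qquad v=\partial w-\alpha w,\qquad w_r(X)=r^{-\alpha}w(rX),
\]
and let $f_r$, $v_r$ be the corresponding quantities for $w_r$. In any affine coordinates, $v$ is the function $v_Z=(X-Z)\cdot Dw-\alpha(Z)w$.

Let $\nu=\min\{1,\alpha-1\}$ if $q\geq3$, and $\nu=\min\{1,2\alpha-2\}$ if $q=2$. We write $O(r^{a-})$ for a quantity which is $O(r^{a-\varepsilon})$ as $r\to0$ for every $\varepsilon>0$. The implied constants may depend on $Z$.

\begin{lemma}\label{errors}
We have $\sup_{B_r}|Du-p_0|=O(r^{\min\{1,\alpha-1\}-})$. For each fixed $R$,
\[
\sup_{B_R}(|w_r|+|Dw_r|)+\|D^2w_r\|_{B_R}=O(r^{0-}),\qquad\sup_{B_s(Y)\subset B_R}s\|f_r\|_{B_s(Y)}=O(r^{\nu-}).
\]
Moreover, each Jacobi field $V$ of $w_r$ with bounded coefficients satisfies
\begin{equation}\label{sup}
\sup_{B_1}|V|\leq C(n)\|V\|_{B_2}+O(r^{\nu-}).
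\end{equation}
\end{lemma}

\begin{proof}
Let $G(r)=\sup_{B_r}|Dw|$ and $\omega(r)=\sup_{B_r}|Du-p_0|\leq Cr^\mu$. By Lemma~\ref{local},
\begin{equation}\label{fbound}
s\|f\|_{B_s(Y)}\leq C\omega(4r)G(4r)\qquad\text{if }B_s(Y)\subset B_{2r}.
\end{equation}
Apply Lemma~\ref{Jlemma}(ii) to each $D_kw$, with $s=r^N$ for a large $N$, and use H\"older continuity below that scale. This gives
\[
G(r)\leq O(r^{\alpha-1-})+Cr^\mu|\log r|\,G(4r).
\]
Hence $G(r)=O(r^{\alpha-1-})$. The bound for $\omega$ follows from Lemma~\ref{average}(ii), and that for $D^2w_r$ from Lemma~\ref{local}. If $q\geq3$, the bound for $f_r$ is now \eqref{fbound}.

If $q=2$, subtracting the equations of the two sheets gives
\[
|f|\leq C(|Du_a-p_0|+|Dw|^2)|D^2w|+C|Dw||D^2u_a| .
\]
By Lemma~\ref{average}(i), $\sup_{B_r}|Du_a-p_0|=O(r^{\nu-})$. By the last estimate of Lemma~\ref{local} and the interior $W^{2,2}$ estimate, $s\|D^2u_a\|_{B_s(Y)}=O(r^{\nu-})$ for $B_s(Y)\subset B_r$. This gives the bound for $f_r$ in this case too.

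Finally, the H\"older seminorm of $|V|$ on $B_2$ is $O(r^{-\alpha})$. So \eqref{sup} follows from Lemma~\ref{Jlemma}(ii), again with $s=r^N$.
\end{proof}

Fix a smooth, radial, radially non-increasing function $\eta$, equal to $1$ on $B_1$ and supported in $B_2$. From now on $\zeta\geq0$ is the compactly supported radial function with $D\zeta=-\eta X$. A dot denotes $r\,d/dr$. Put
\[
H(r)=\int\eta(X)|w(rX)|^2dX,\qquad V_\lambda(r)=\int\eta(X)|(\partial w-\lambda w)(rX)|^2dX .
\]
For every $\lambda$ we have the pointwise identity
\begin{equation}\label{algebra}
(\partial^2-4\lambda\partial+4\lambda^2)|w|^2=4|\partial w-\lambda w|^2+2X\cdot(w\,Dv-v\,Dw).
\end{equation}
Apply it to $w_r$, multiply by $\eta$ and integrate. Lemmas~\ref{Jlemma}(iii) and \ref{errors} give, uniformly in $\lambda$,
\begin{equation}\label{Hidentity}
r^{2\lambda}(r^{-2\lambda}H)^{\cdot\cdot}=\ddot H-4\lambda\dot H+4\lambda^2H=4V_\lambda+O(r^{2\alpha+\nu-}).
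\end{equation}
The following form of the monotonicity of Almgren's frequency will be used twice.

\begin{lemma}\label{ODE}
Let $H\geq0$ be smooth on $(0,r_0]$, with $r^nH$ non-decreasing and
\[
\liminf_{r\to0}\frac{\log H(r)}{2\log r}=\beta<\Lambda<\infty .
\]
Put $H^*(r)=\sup_{r\leq s\leq r_0}(r/s)^{2\Lambda}H(s)$. Suppose that there are functions $V_\lambda\geq0$ such that, for all small $r$ and all $\lambda\in[-n,\Lambda]$,
\[
\ddot H-4\lambda\dot H+4\lambda^2H\geq4V_\lambda-C|\log r|^{-2}H^* .
\]
Then $H^*=H$ for small $r$, $\dot H/(2H)\to\beta$, and $\int_r^{2r}V_\beta(s)\,ds/s=o(H(r))$.
\end{lemma}

\begin{proof}
The hypotheses imply that $H>0$ and that $N=\dot H/(2H)\geq-n/2$. At small radii where $N\leq\Lambda$ and $H^*=H$, the choice $\lambda=N$ gives $\dot N\geq-C|\log r|^{-2}$.

Fix $\lambda\in(\beta,\Lambda)$. Since $r^{-2\lambda}H$ is unbounded, there are arbitrarily small $r_1$ at which it attains its maximum over $[r_1,r_0]$. There $N\leq\lambda$ and $H^*=H$. As $r$ decreases from $r_1$, the equality $H^*=H$ persists for as long as $N\leq\Lambda$, and on this range $N\leq\lambda+C/|\log r_1|$. If $r_1$ is small this is less than $\Lambda$, so the range is all of $(0,r_1]$.

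Thus $N+C/|\log r|$ is monotone and bounded. Hence $N$ has a limit, which must be $\beta$. For the last assertion, integrate $(r^{-2\beta}H)^{\cdot\cdot}$ over $[r,2r]$ and use $(r^{-2\beta}H)^\cdot=2(N-\beta)r^{-2\beta}H$.
\end{proof}

By \eqref{Hidentity}, the lemma applies with $\beta=\alpha$ and $\Lambda=\alpha+\nu/4$, since $H^*\geq cr^{2\Lambda}$. We obtain:

\begin{corollary}\label{doubling}
At every $Z\in\K^*$ we have $\|w\|_{B_{2r}}=O(\|w\|_{B_r})$ and $\|v\|_{B_r}=o(\|w\|_{B_r})$ as $r\to0$.
\end{corollary}

\section{Consequences for sets of dimension greater than $n-3$}

By a \emph{Frostman measure} we mean a non-zero compactly supported measure $\fm$ such that $\fm(B_r(X))\leq r^d$ for all balls, for some $d>n-3$ with $d\geq0$. A Borel set is \emph{thin} if it is null for every Frostman measure. By Frostman's lemma \cite[Theorem 8.8]{Mat}, thin sets have dimension at most $n-3$. For $n=2$ they are empty, as one sees from Dirac masses.

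All the quantities which we attach to a point $Z$ are Borel functions of $Z$. Suppose that a Borel set is not thin. By the theorems of Lusin and Egorov, it has a compact subset which carries a Frostman measure, on which these quantities are continuous, and on which any countable list of pointwise limits and $O$-estimates holds uniformly. We call this \emph{passing to a uniform subset}.

Let $b\geq2$ be an integer, and let $Q_j(Z)$ be the half-open $b$-adic cube of side $b^{-j}$ containing $Z$. A cube $Q$ of side $\ell$, with $\fm(Q)>0$, is \emph{spread} if
\[
\fm\{X\in Q:\op{dist}(X,L)\geq\ell/b\}>b^{-3}\fm(Q)
\]
for every affine subspace $L$ of dimension at most $n-3$. For $n=2$ there is no condition. If $Q$ is spread and $\fm(Q\setminus G)\leq b^{-3}\fm(Q)$, we can choose points $Z_0,\dots,Z_{n-2}\in G\cap Q$ one after another so that
\begin{equation}\label{independent}
|(Z_1-Z_0)\wedge\dots\wedge(Z_{n-2}-Z_0)|\geq(\ell/b)^{n-2}.
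\end{equation}
Let $N_j(Z)$ be the number of spread cubes among $Q_0(Z),\dots,Q_{j-1}(Z)$.

\begin{lemma}\label{spread}
Let $\fm$ be a Frostman measure and let $c=(d-n+3)/6$. If $b$ is large enough, then for $\fm$-a.e.\ $Z$ we have $N_j(Z)>cj$ for all large $j$.
\end{lemma}

\begin{proof}
Suppose that $Q$ is not spread. Then all but $b^{-3}\fm(Q)$ of its mass lies in $C(n)b^{n-3}$ of its $b^n$ children $Q'$. By the Cauchy--Schwarz inequality, $\sum\fm(Q')^{1/2}\leq C(n)b^{(n-3)/2}\fm(Q)^{1/2}$. For every $Q$, the same sum is at most $b^{n/2}\fm(Q)^{1/2}$. Summing over the cubes of side $b^{-j}$, we get by induction
\[
\sum_Q\fm(Q)^{1/2}b^{-3N_j/2}\leq C\big(C(n)b^{(n-3)/2}\big)^j .
\]
Since $\fm(Q)^{1/2}\leq Cb^{-jd/2}$, it follows that $\fm\{N_j\leq cj\}\leq C(C(n)b^{-3c/2})^j$. For large $b$ this is summable.
\end{proof}

Write $X=(x,y)\in\R^2\times\R^{n-2}$ and $z=x_1+ix_2=\varrho e^{i\theta}$.

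\begin{lemma}\label{fourier}
Let $O'\Subset O$ be bounded open sets invariant under rotations of $x$. Let $\psi\in\W$ be $q$-valued on $O$, let $\lambda\geq1$, and put
\[
\mathcal D=\int_O\big(|\partial\psi-\lambda\psi|^2+|D_y\psi|^2+|\Delta\psi|^2\big).
\]
\begin{enumerate}
\item[(i)] $\int_{O'}\eta\,(|\psi_\theta|^2-\lambda^2|\psi|^2)\leq C\mathcal D$, where $C$ depends on $q$, $\lambda$, $O$ and $O'$.
\item[(ii)] If $\op{dist}(\lambda,j^{-1}\mathbb Z)\geq\varepsilon$ for every length $j$ of a cycle of $\psi$, then $\varepsilon^2\int_{O'}|\psi|^2\leq C\mathcal D$. Here $C$ depends on $O$, $O'$ and an upper bound for $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V=\varrho\psi_\varrho-\lambda\psi=(\partial\psi-\lambda\psi)-y\cdot D_y\psi$. Then
\[
\psi_{\theta\theta}+\lambda^2\psi=\varrho^2(\Delta\psi-\Delta_y\psi)-\varrho V_\varrho-\lambda V .
\]
By Lemma~\ref{Jlemma}(i), $\int_{O'}|\psi_{\theta\theta}+\lambda^2\psi|^2\leq C\mathcal D$. Now expand each cycle in a Fourier series. The frequencies $k$ lie in the closed discrete set $\mathbb Q_q$, on which $k^2-\lambda^2\leq C(k^2-\lambda^2)^2$. This gives (i). In case (ii) we have $|k^2-\lambda^2|\geq\varepsilon$.
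\end{proof}

\begin{lemma}\label{rational}
The set $\{Z\in\K^*:\alpha(Z)\notin\mathbb Q_q\}$ is thin.
\end{lemma}

\begin{proof}
Otherwise pass to a uniform subset $E$. On $E$ the order is bounded, and is bounded away from $\mathbb Q_q$. By Lemma~\ref{spread}, there are cubes with sides $\ell\to0$ containing points $Z_i\in E$ which satisfy \eqref{independent}. We have
\begin{equation}\label{difference}
v_{Z_0}-v_{Z_i}=(Z_i-Z_0)\cdot Dw+(\alpha(Z_i)-\alpha(Z_0))w .
\end{equation}
Use coordinates adapted to $Z_0$ in which the $Z_i$ span $\{x=0\}$. Corollary~\ref{doubling} at the points $Z_i$, the continuity of $\alpha$ on $E$, and Lemma~\ref{local} give
\[
\|v\|_{B_{2\ell}}+\ell\|D_yw\|_{B_{2\ell}}+\ell^2\|f\|_{B_{2\ell}}=o(\|w\|_{B_\ell}).
\]
This contradicts Lemma~\ref{fourier}(ii), applied to $w_\ell$ with $O'=B_1$ and $O=B_2$.
\end{proof}

\section{Decay of the Weiss energy}

For $Z\in\K^*$, in adapted coordinates, put
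\[
I_Z(r)=\int_0^rs^{-2\alpha}\|v\|^2_{B_s}\frac{ds}s,\qquad\widetilde v=v-y\cdot D_yw=\varrho w_\varrho-\alpha w .
\]

\begin{lemma}\label{weiss}
There is $C=C(n,q,\alpha)$ such that, uniformly over all choices of adapted coordinates $(x,y)$,
\[
I_Z(r)\leq C\big(\|v_r\|^2_{B_4}+\|D_yw_r\|^2_{B_4}\big)+O(r^{\nu-}).
\]
\end{lemma}

\begin{proof}
For $\lambda<\alpha$, Lemma~\ref{errors} shows that $(r^{-2\lambda}H)^\cdot\to0$ as $r\to0$. Integrate \eqref{Hidentity} from $0$, let $\lambda\uparrow\alpha$, and use Fatou's lemma. This gives $I_Z(r)\leq C(r^{-2\alpha}H)^\cdot+O(r^{\nu-})$.

For the rest of the proof we write $w$ for $w_r$, and likewise for $f$ and $\widetilde v$. Integration by parts gives
\[
\tfrac12(r^{-2\alpha}H)^\cdot=\int\big(\zeta|Dw|^2-\alpha\eta|w|^2\big)+\int\zeta\,w\cdot f .
\]
Multiplying $\Delta w=f$ by $\zeta\widetilde v$ and integrating by parts gives
\[
\int\zeta f\cdot\widetilde v=\int\zeta\big(|D_yw|^2+\alpha|Dw|^2\big)-\int\eta\big(\tfrac12\varrho^2|Dw|^2-\widetilde v\cdot\partial w\big).
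\]
Substituting $\varrho w_\varrho=\widetilde v+\alpha w$ in the last integral, we obtain
\begin{align*}
\alpha\int\big(\zeta|Dw|^2-\alpha\eta|w|^2\big)={}&\frac12\int\eta\big(|w_\theta|^2-\alpha^2|w|^2\big)+\int\zeta\big(f\cdot\widetilde v-|D_yw|^2\big)\\
&+\frac12\int\eta\big(\varrho^2|D_yw|^2-|\widetilde v|^2-2\widetilde v\cdot(y\cdot D_yw)\big).
\end{align*}
Apply Lemma~\ref{fourier}(i) to the first term on the right. Every term containing $f$ is $O(r^{\nu-})$ by Lemma~\ref{errors}, and the other terms are quadratic in $v$ and $D_yw$.
\end{proof}

Call $Z\in\K^*$ \emph{good} if $\|v_r\|_{B_1}=O(r^\gamma)$ for some $\gamma>0$ and
\[
\liminf_{r\to0}\,\min_T\|D_Tw_r\|_{B_1}=0 .
\]
Here $T$ ranges over the $(n-2)$-dimensional subspaces, and $D_T$ is the derivative along $T$.

\begin{theorem}\label{good}
The points of $\K^*$ which are not good form a thin set.
\end{theorem}

\begin{proof}
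Suppose not. By Lemma~\ref{rational} we may pass to a uniform subset $E$ of such points on which $\alpha$ is constant. Let $\fm$ be a Frostman measure on $E$. Put $r_j=Kb^{-j}$, and choose first $K$ and then $b$ large. We can arrange that Lemma~\ref{spread} applies, and that whenever $Z,Z'\in E$ lie in one cube of side $b^{-j}$, the adapted ball of radius $4r_{j+1}$ about $Z$ lies in the adapted ball of radius $r_j/2$ about $Z'$. For large $j$ define
\[
F_j(Z)=I_Z(r_j)+r_j^{\nu/2},\qquad\delta_j=F_j-F_{j+1}.
\]
These functions are bounded on $E$. By the definition of $I_Z$, in coordinates adapted to $Z$,
\begin{equation}\label{drop}
\delta_j(Z)\geq c\big(r_j^{-2\alpha}\|v_Z\|^2_{B_{r_j/2}}+r_j^{\nu/2}\big).
\end{equation}

Let $Q$ be a spread cube of side $b^{-j}$, and let $\bar\delta$ be the $\fm$-average of $\delta_j$ over $Q$. By Chebyshev's inequality there are points $Z_i\in E\cap Q$ which satisfy \eqref{independent} and $\delta_j(Z_i)\leq b^3\bar\delta$. Let $T$ be the span of the $Z_i-Z_0$, and let $Z\in E\cap Q$. By \eqref{difference} and \eqref{drop}, the mean square of $r_j^{1-\alpha}D_Tw$ over the adapted ball of radius $4r_{j+1}$ about $Z$ is at most $C\bar\delta$. Lemma~\ref{weiss}, with $\{x=0\}$ corresponding to $T$, therefore gives
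\[
F_{j+1}(Z)\leq C(\delta_j(Z)+\bar\delta).
\]
Integrating over $Q$, we get $\int_QF_{j+1}\,d\fm\leq\vartheta\int_QF_j\,d\fm$, where $\vartheta=2C/(1+2C)<1$ is independent of $Q$ and $j$.

On all other cubes we still have $F_{j+1}\leq F_j$. Since $N_j$ and $N_{j+1}$ are constant on cubes of side $b^{-j}$, the sequence $\int\vartheta^{-N_j}F_j\,d\fm$ is non-increasing. Hence $\sum_jj^{-2}\vartheta^{-N_j}F_j$ is finite $\fm$-a.e. By Lemma~\ref{spread}, $F_j(Z)$ decays geometrically for $\fm$-a.e.\ $Z$. Thus $\|v_r\|_{B_1}=O(r^\gamma)$ at these points, for some $\gamma>0$.

Pass to a further uniform subset, on which this estimate is uniform, and apply Lemma~\ref{spread} again. Some point $Z$ of this subset lies in arbitrarily small spread cubes. By \eqref{independent} and \eqref{difference}, such a cube of side $\ell$ gives a subspace $T$ with $\|D_Tw_\ell\|_{B_1}\leq C\ell^\gamma$ at $Z$. So $Z$ is good, a contradiction.
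\end{proof}

\section{Graphical representation relative to the tangent function}

\begin{lemma}\label{tangent}
Let $Z$ be good, and let $\gamma\in(0,\nu)$ be any exponent with $\|v_r\|_{B_1}=O(r^\gamma)$. In suitable adapted coordinates there is a cylindrical function $\varphi=\sum_l\lb\op{Re}(c_lz^\alpha)\rb$ such that $Jw_r\to J\varphi$ in $L^2_{\rm loc}$ and
\begin{equation}\label{expansion}
\G(w,\varphi)+|v|+|X||D_yw|=O(|X|^{\alpha+\gamma}).
\end{equation}
Let $\mathbf c=\frac2\alpha z^{1-\alpha}D_zw$, where $D_z=\frac12(D_1-iD_2)$. This is a $q$-valued function on the universal cover of $\{x\neq0\}$, defined for small $|X|$. For all small $\sigma>0$,
\begin{equation}\label{cusp}
\G\Big(\mathbf c,\sum_l\lb c_l\rb\Big)=O(|X|^{\gamma/4})\qquad\text{in }\ \cU=\{|x|>|X|^{1+\sigma}\}.
\end{equation}
\end{lemma}

\begin{proof}
On almost every ray, $r\frac d{dr}(w_r,Dw_r)=(v_r,Dv_r)$. By Lemmas~\ref{Jlemma}(i) and \ref{errors}, the right side is $O(r^\gamma)$ in $L^2(B_R)$ for each $R$. So $Jw_r$ converges in $L^2(B_R)$ at the rate $r^\gamma$. Consequently $\|D_Tw_r\|_{B_1}$ converges at this rate, uniformly in $T$. As $Z$ is good, the limit vanishes for some $T$, which we take to be $\{x=0\}$.

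By \eqref{sup}, $v_r$ and $D_yw_r$ are $O(r^\gamma)$ uniformly on bounded sets. Put $G_r=|Dv_r|+|DD_yw_r|+|f_r|$. By Lemma~\ref{Jlemma}(i),
\[
s\|G_r\|_{B_s(Y)}\leq Cr^\gamma\qquad\text{for all }B_s(Y)\subset B_2 .
\]
The function $h=D_zw_r$ satisfies
\begin{gather*}
4D_{\bar z}h=f_r-\Delta_yw_r,\qquad D_yh=D_zD_yw_r,\\
zD_zh-(\alpha-1)h=D_zv_r-\bar zD_{\bar z}h-y\cdot D_yh .
\end{gather*}
Hence $\mathbf c_r(X)=\mathbf c(rX)=\frac2\alpha z^{1-\alpha}h$ satisfies $|D\mathbf c_r|\leq C\varrho^{-\alpha}G_r$ in $B_2$. So the limit of $\mathbf c_r$ is a constant $\sum_l\lb c_l\rb$. A deck transformation multiplies $\mathbf c_r$ by $e^{-2\pi i\alpha}$, so this constant has the required invariance.

Since $w=\op{Re}(\mathbf cz^\alpha)-\widetilde v/\alpha$, the limit of $Jw_r$ is $J\varphi$. Integration along rays gives $\G(w(X),\varphi(X))\leq\int_0^1t^{-\alpha-1}|v(tX)|\,dt$, which completes \eqref{expansion}. Also $\varphi\neq0$, since the order at $Z$ is $\alpha$.

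Finally let $\Theta=\G(\mathbf c_r,\sum_l\lb c_l\rb)$. Let $|Y|=1$, and let $\varrho>0$ be the distance of $Y$ from the axis. Then
\[
\|\Theta\|_{B_{\varrho/2}(Y)}\leq C\varrho^{-\alpha-n}r^\gamma,\qquad s\|D\Theta\|_{B_s(Y)}\leq C\varrho^{-\alpha}r^\gamma\quad(s\leq\varrho/2).
\]
Use the Poincar\'e inequality on dyadic balls down to the radius $\varrho r^N$, with $N$ large. Below that radius use the bound $C(\varrho r)^{-\alpha}$ for the H\"older seminorm of $\Theta$. We get $\Theta(Y)\leq C\varrho^{-\alpha-n}r^\gamma|\log r|$. This gives \eqref{cusp} whenever $\sigma\leq\gamma/(4\alpha+4n)$.
\end{proof}

For good $Z$, let $T_Z$ be the axis $\{x=0\}$, regarded as a linear subspace in the original coordinates. Since $\alpha>1$ and $\varphi\neq0$, the function $\varphi$ is invariant in no other direction. So, in the original coordinates, there is $K$ such that for $r\leq1/K$ and $e\perp T_Z$,
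\begin{equation}\label{Kbounds}
\|v_Z\|_{B_r(Z)}+r\|D_{T_Z}w\|_{B_r(Z)}\leq Kr^{\alpha+\gamma},\qquad r\|e\cdot Dw\|_{B_r(Z)}\geq K^{-1}|e|r^\alpha .
\end{equation}

\begin{lemma}\label{axes}
Suppose that $Z$ and $Z'$ satisfy \eqref{Kbounds} with the same $\alpha$, $\gamma$ and $K$, and that $r=|Z-Z'|\leq1/(2K)$. Then $\op{dist}(Z'-Z,T_Z)\leq Cr^{1+\gamma}$, and the angle between $T_Z$ and $T_{Z'}$ is at most $Cr^\gamma$.
\end{lemma}

\begin{proof}
Let $e$ be either $(Z'-Z)/r$ or a unit vector in $T_{Z'}$. By \eqref{difference} and \eqref{Kbounds}, $r\|e\cdot Dw\|_{B_r(Z)}\leq Cr^{\alpha+\gamma}$. The same bound holds for the component of $e$ along $T_Z$, and hence for its orthogonal component. By \eqref{Kbounds}, the latter has length at most $Cr^\gamma$.
\end{proof}

By \eqref{cusp}, at points of $\cU$ near the origin each sheet of $\mathbf c$ is close to exactly one of the distinct values among the $c_l$. We say that the sheets attached to one value form a \emph{group}. Locally each group is a piece of $w$. From every sheet of $w$ subtract $\op{Re}(c_lz^\alpha)$, where $c_l$ is the value attached to it. This defines a $q$-valued function $\psi\in\W$ on $\cU$ near the origin, and sheet by sheet
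\begin{equation}\label{psi}
\Delta\psi=f,\qquad D_y\psi=D_yw,\qquad\partial\psi-\alpha\psi=v,\qquad\varrho\psi_\varrho-\alpha\psi=\widetilde v .
\end{equation}
Also $|\psi|=O(|X|^{\alpha+\gamma/4})$, by \eqref{expansion}, \eqref{cusp} and the identity $w=\op{Re}(\mathbf cz^\alpha)-\widetilde v/\alpha$.

\section{Non-concentration estimates and the optimal rate of decay}

Let $Z$ be good, and keep the notation of the last section. Since $\alpha\in\mathbb Q_q$ and $\alpha>1$, we have $\alpha\geq1+1/q$, and so $\nu\geq\gamma_q$. Fix $\Lambda\in(\alpha,\alpha+\gamma_q)$ and a small $r_0$. Put
\[
\widehat H(r)=\int\eta(X)\,(1_{\cU}|\psi|^2)(rX)\,dX,\qquad\beta=\liminf_{r\to0}\frac{\log\widehat H(r)}{2\log r}\in(\alpha,\infty].
\]
Let $S(r)=(\widehat H^*(r)+r^{2\Lambda})^{1/2}$, with $\widehat H^*$ as in Lemma~\ref{ODE}. Note that $S(2r)\leq2^\Lambda S(r)$.

\begin{lemma}\label{nonconcentration}
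For small $r$, $\ \sup_{B_r}(|v|+r|D_yw|)+\sup_{B_r\cap\cU}|\psi|\leq CS(r)$.
\end{lemma}

\begin{proof}
Let $G(r)=\sup_{B_r}(|v|+r|D_yw|)$. By \eqref{sup},
\[
G(r)\leq C\big(\|v\|_{B_{2r}}+r\|D_yw\|_{B_{2r}}+r^\Lambda\big).
\]
The part of $B_{2r}$ where $\varrho<\delta r$ contributes at most $C\delta G(2r)$. For small $r$ the rest contributes at most $C_\delta S(r)$, by \eqref{psi} and Lemma~\ref{Jlemma}(i) for $\psi$. With $\delta$ small we get $G(r)\leq2^{-\Lambda-1}G(2r)+CS(r)$. Iteration gives $G\leq CS$.

Lemma~\ref{Jlemma}(ii), applied to $\psi$ as in the proof of \eqref{sup}, gives $|\psi|\leq CS(r)$ on $\{\varrho=r,\ |y|\leq r\}$. Each point of $B_r\cap\cU$ is joined to this set by a segment in $\cU$ on which $\theta$ and $y$ are constant. Along it $(\varrho^{-\alpha}\psi)_\varrho=\varrho^{-\alpha-1}\widetilde v$ and $|\widetilde v|\leq CS(r)$. Integrating gives the bound for $\psi$.
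\end{proof}

\begin{lemma}\label{second}
Suppose that $\beta<\Lambda$, and put $\psi_r(X)=\psi(rX)/\widehat H(r)^{1/2}$ for $rX\in\cU$. As $r\to0$, the $\psi_r$ are uniformly bounded on bounded sets, and
\[
\Delta\psi_r\to0,\qquad\partial\psi_r-\beta\psi_r\to0\qquad\text{in }L^2_{\rm loc}(\{x\neq0\}).
\]
\end{lemma}

\begin{proof}
We verify the hypothesis of Lemma~\ref{ODE} for $\widehat H$. Fix a small $r$ and put $t=|\log r|$. Replace $w(X)$ and $\psi(X)$ by $w(rX)/S(r)$ and $\psi(rX)/S(r)$, and let $v$, $\widetilde v$, $f$ be the corresponding quantities. We write $\approx$ for equality up to $O(r^\varepsilon)$, for some fixed $\varepsilon>0$.

Since $\Lambda<\alpha+\nu$, we have $\|f\|_{B_8}\approx0$. By Lemmas~\ref{nonconcentration} and \ref{Jlemma}(i), the functions $v$, $\widetilde v$ and $D_yw$ are bounded in $L^\infty\cap W^{1,2}(B_4)$. The function $\psi$ is defined and bounded on $B_4\cap\{\varrho\geq r^{4\sigma/5}\}$.

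Let $\chi$ be a fixed smooth function of $(\log\varrho)/t$, with values in $[0,1]$, which is $0$ for $\varrho\leq r^{3\sigma/5}$ and $1$ for $\varrho\geq r^{2\sigma/5}$. Then $|\varrho\chi_\varrho|\leq C/t$. We call $B_2\cap\{\varrho\leq r^{2\sigma/5}\}$ the \emph{tube}; its volume is $\approx0$. Let $\mathcal N=B_2\cap\{r^{3\sigma/5}\leq\varrho\leq r^{2\sigma/5}\}$. There is a logarithmic cut-off function, equal to $1$ on $\mathcal N$ and supported in $B_4\cap\{r^{4\sigma/5}<\varrho<r^{\sigma/5}\}$, whose Dirichlet energy is at most $C/t$. So Lemma~\ref{Jlemma}(i) gives
\begin{equation}\label{neck}
\int_{\mathcal N}\big(|D\psi|^2+|Dv|^2\big)\leq C/t .
\end{equation}
The same lemma shows that $\zeta\chi\psi$ is bounded in $W^{1,2}$.

Let $\eta_0=\eta$ and $\eta_{j+1}=-\op{div}(\eta_jX)$. For $j=0,1,2$, the number $S^{-2}(r\frac d{dr})^j\widehat H$ is the integral of $\eta_j|\psi|^2$ over $r^{-1}\cU$. Starting from $\chi\eta$ instead of $\eta$ changes each $\eta_j$ by a bounded function supported in the tube. So this number is $\approx\int\chi\eta\,\partial^j|\psi|^2$. By \eqref{psi}, identity \eqref{algebra} holds with $\psi$ in place of $w$. Hence, uniformly for $\lambda\in[-n,\Lambda]$,
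\begin{equation}\label{secondH}
S^{-2}r^{2\lambda}(r^{-2\lambda}\widehat H)^{\cdot\cdot}\approx4\int\chi\eta\,|\partial\psi-\lambda\psi|^2-2\int\chi\,D\zeta\cdot\mathcal J,
\end{equation}
where $\mathcal J=\psi\,Dv-v\,D\psi$. By Lemma~\ref{Jlemma}(iii), $\int\chi\,D\zeta\cdot\mathcal J\approx-\int\zeta\,D\chi\cdot\mathcal J$.

A direct estimate of the last integral gives only $C/t$. To improve it we use the field $\mathcal J'=\widetilde v\,Dv-v\,D\widetilde v$, which is defined across the tube. Applying \eqref{jacobi} to $v$ and to the $y$-derivatives of $w$ shows that
\[
\Big|\int D\widetilde v\cdot D\phi-2\int\Delta_yw\cdot\phi\Big|\leq C\|f\|_{B_4}\|\phi\|_{W^{1,2}}
\]
for $\phi$ supported in $B_2$. Take $\phi=\zeta(1-\chi)v$ here, take $\phi=\zeta(1-\chi)\widetilde v$ in \eqref{jacobi} for $v$, and subtract. A function which is bounded in $L^2$ has integral $\approx0$ over the tube. So we get first $\int D(\zeta(1-\chi))\cdot\mathcal J'\approx0$, and then $\int\zeta\,D\chi\cdot\mathcal J'\approx0$.

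Put $h=\alpha\psi+\widetilde v=\varrho\psi_\varrho$. Then $\alpha\mathcal J+\mathcal J'=h\,Dv-v\,Dh$ and $h_\varrho=\varrho(f-\Delta_yw)-\varrho^{-1}\psi_{\theta\theta}$. Integrating by parts in $\theta$, we find
\begin{align*}
\alpha\int\zeta\,D\chi\cdot\mathcal J&\approx\int\zeta\chi_\varrho\,(h\cdot v_\varrho-v\cdot h_\varrho)\\
&=\int\zeta\varrho\chi_\varrho\big(\psi_\varrho\cdot v_\varrho-\varrho^{-2}\psi_\theta\cdot v_\theta-v\cdot(f-\Delta_yw)\big).
\end{align*}
By \eqref{neck} this is $O(t^{-2})$.

Since $\beta$ is finite, $\widehat H(r_0)>0$, and so $S^2\leq C\widehat H^*$. Thus \eqref{secondH} gives the hypothesis of Lemma~\ref{ODE}, with $V_\lambda=S^2\int\chi\eta|\partial\psi-\lambda\psi|^2$. That lemma shows that $S^2\leq C\widehat H$ for small $r$, that $\widehat H(Rr)/\widehat H(r)\to R^{2\beta}$ for each $R$, and that $\partial\psi_r-\beta\psi_r\to0$ away from the axis. The other assertions now follow from Lemmas~\ref{nonconcentration} and \ref{errors}.
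\end{proof}

Let $\psi^\circ$ be obtained from $\psi$ by subtracting from each sheet the average of its group. Equivalently, $\psi^\circ$ is obtained in this way from $w$. Define $\psi^\circ_r$ from $\psi_r$ in the same manner.

\begin{lemma}\label{noncylindrical}
If $\beta<\Lambda$, there is $\delta>0$ such that $\int_{B_3\cap\{\varrho>\delta\}}|D_y\psi^\circ_r|^2\geq\delta$ for all small $r$.
\end{lemma}

\begin{proof}
Let $k$ be the denominator of $\alpha$ in lowest terms. The average of $\psi_r$ over one group is single-valued on the $k$-fold cover of $\{x\neq0\}$. By Lemma~\ref{second}, these averages are precompact in $L^2_{\rm loc}$. Each limit $U$ is harmonic, bounded on bounded sets, and homogeneous of degree $\beta$. We claim that $U=0$.

The axis has zero capacity, so $U$ has locally finite energy up to the axis. For the same reason the squares of its difference quotients in $y$, summed over the cover, are subharmonic across the axis. Hence $D_yU$ is bounded on bounded sets, and by induction so are all $y$-derivatives of $U$. By homogeneity, $U$ is a polynomial in $y$. If $U\neq0$, a coefficient of top degree is a non-zero homogeneous harmonic function of $x$ on the cover. This forces $\beta\in\alpha+k^{-1}\mathbb Z$. When $q=2$, one turn about the axis multiplies $U$ by $e^{2\pi i\alpha}=\pm1$, and it forces $\beta\in\alpha+\mathbb Z$. Both contradict $\alpha<\beta<\alpha+\gamma_q$, and the claim follows.

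Therefore $\int\eta|\psi^\circ_r|^2\to1$. This is impossible if $q=2$, since each group is then a single sheet. So $q\geq3$. As the $\psi_r$ are uniformly bounded, there is $\delta>0$ with $\int_{B_2\cap\{\varrho>2\delta\}}|\psi^\circ_r|^2\geq1/2$ for small $r$.

Parametrize $\psi_r^\circ$ on circles by the cycles of $w$. A cycle attached to a non-zero value $c_l$ has length $j\leq q$ divisible by $k$. At least $k$ sheets are attached to non-zero values, so a cycle attached to the value $0$ has length $j\leq q-k$. In both cases $L=\op{lcm}(j,k)\leq1/\gamma_q$, and $j^{-1}\mathbb Z\subset\alpha+L^{-1}\mathbb Z$. So $j^{-1}\mathbb Z$ does not meet the interval $(\alpha,\alpha+\gamma_q)$, which contains $\beta$. Apply Lemma~\ref{fourier}(ii) to $\psi^\circ_r$ with $\lambda=\beta$, and use Lemma~\ref{second}. The result follows after decreasing $\delta$.
\end{proof}

\begin{theorem}\label{rate}
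Every $Z\in\K^*$ outside a thin set is good and satisfies \eqref{expansion} for every $\gamma<\gamma_q$.
\end{theorem}

\begin{proof}
By Theorem~\ref{good} we need only consider good points. Suppose that $\beta\geq\alpha+\gamma_q$ at such a point. Then $S(r)=O(r^\Lambda)$ for every $\Lambda\in(\alpha,\alpha+\gamma_q)$, and Lemmas~\ref{nonconcentration} and \ref{tangent} give the conclusion.

So if the theorem fails, we can pass to a uniform subset $E$ of good points on which $\alpha$, $\sigma$, $\Lambda$ and the number $\delta$ of Lemma~\ref{noncylindrical} are constant and $\beta<\Lambda$. We may assume that \eqref{Kbounds} holds on $E$ with fixed $\gamma>0$ and $K$, and that the distinct values among the $c_l$ are uniformly separated. By Lemma~\ref{spread}, there are cubes with sides $\ell\to0$ containing points $Z_i\in E$ which satisfy \eqref{independent}. Label them so that $\widehat H(\ell)$ is largest at $Z_0$, and call this value $h^2$. Use the coordinates of Lemma~\ref{tangent} at $Z_0$, and let $O=B_{3\ell}\cap\{\varrho>\delta\ell\}$.

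By Lemma~\ref{axes}, $O$ stays at distance at least $c\ell$ from each axis $Z_i+T_{Z_i}$. Consider two sheets of $w$ at a point of $O$. By \eqref{expansion} and \eqref{cusp}, their derivatives differ by $o(\ell^{\alpha-1})$ if they are in the same group for $Z_i$, and by at least $c\ell^{\alpha-1}$ otherwise. So on $O$ the groups, and hence the function $\psi^\circ$, are the same for all $i$.

Lemma~\ref{second} at $Z_i$ gives
\[
\|(X-Z_i)\cdot D\psi^\circ-\beta(Z_i)\psi^\circ\|_O=o(h).
\]
Lemmas~\ref{second} and \ref{Jlemma}(i) at $Z_0$ give $\|\psi^\circ\|_O+\ell\|D\psi^\circ\|_O\leq Ch$. Since $\beta$ is continuous on $E$, subtraction yields $\|(Z_i-Z_0)\cdot D\psi^\circ\|_O=o(h)$. By Lemma~\ref{axes}, the vectors $Z_i-Z_0$ are within $o(\ell)$ of $\{x=0\}$. By \eqref{independent}, it follows that $\ell\|D_y\psi^\circ\|_O=o(h)$. This contradicts Lemma~\ref{noncylindrical}.
\end{proof}

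\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorems A and C]
Let $\mathcal E\subset\K^*$ be the thin set of Theorem~\ref{rate}, and fix $\gamma\in(0,\gamma_q)$. Then $\K^*\setminus\mathcal E$ is a countable union of sets of small diameter, on each of which \eqref{Kbounds} holds with fixed $\alpha$ and $K$. By Lemma~\ref{axes} and Whitney's extension theorem, each of these sets lies in a $C^{1,\gamma}$ graph of dimension $n-2$.

In particular the relatively closed set $\K^*$ is $\mathcal H^{n-1}$-null, so $\Omega\setminus\K^*$ is connected. The interior of $\K$ is both open and closed in $\Omega\setminus\K^*$. Hence either $w\equiv0$ or $\K=\K^*$.

Theorem A is now \eqref{expansion}, written in the original coordinates. The function $\varphi^{(Z)}$ is unique because its degree is the order at $Z$ and it is the limit of the $w_r$. Theorem C follows from Theorems~\ref{W22} and \ref{UC}, since a point at which $w$ vanishes to infinite order lies in $\K$.
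\end{proof}

\begin{proof}[Proof of Theorem A$'$]
Assume $P=0$. Put $p=Du_a(0)$, $\Pi X=(X,pX)$ and $e=\sum_l\lb u_l-pX\rb$. For $Y\in\R^m$ write $(0,Y)=\Pi BY+NY$, where $B$ is linear and $N:\R^m\to T_PM^\perp$ is an isomorphism. In the coordinates $(X,Y)\mapsto\Pi X+NY$, the varifold $M$ is the image of the graph of $e$ under the shear $(X,Y)\mapsto(X+BY,Y)$. By Lemma~\ref{errors}, the Lipschitz constant of $e$ on $B_{2r}$ is $\omega=O(r^{1/q-})$. So near the origin this image is the graph of a Lipschitz $q$-valued function $\widetilde e$ (see \cite[Section 5]{DS15}), and $\widetilde u(\Pi X)=N\widetilde e(X)$.

Given a small $X$, define $X'$ by $X'+Be_a(X')=X$, and put $r=|X'|$ and $d=|w(X')|=O(r^\alpha)$. If $X''+Be_l(X'')=X$, then $|X''-X'|\leq Cd$. On a ball of radius $2Cd$ about $X'$, the function $e$ splits into pieces with disjoint ranges, each of diameter $O(\omega d)$. A piece with $j$ sheets contributes exactly $j$ values to $\widetilde e(X)$. Indeed the maps $X''\mapsto X''+tB(e_l(X'')-e_a(X'))$, $0\leq t\leq1$, omit $X'$ on the boundary of the ball, so the degree is preserved. Hence $\G(\widetilde e(X),e(X'))=O(\omega d)$, which is also clear if $d=0$.

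We have $e_s=w$ and $|X-X'|\leq C\omega r$, and $\varphi^{(Z)}$ has Lipschitz constant $O(r^{\alpha-1})$ on $B_{Cr}$. So Theorem A gives, for every $\gamma<\gamma_q$,
\[
\G\big(\widetilde e_s(X),\varphi^{(Z)}(A_ZX)\big)=O(r^{\alpha+\gamma}+\omega r^\alpha).
\]
Since $|\Pi X|=|A_ZX|$, the function $\varphi^{(P)}(\Pi X)=N\varphi^{(Z)}(A_ZX)$ is cylindrical on $T_PM$. Finally $\min\{\gamma_q,1/q\}=\min\{\gamma_q,1/2\}$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The preceding arguments apply to every piece of $u$ with at least two sheets. A piece defined on a ball is determined by its jet at the centre. So there are only countably many pieces $u'$ defined on balls with rational centre and radius. Let $\mathcal E'$ be the union of their exceptional sets.

Each piece in the splitting at a point $Z$ restricts to one of these, with $Z\in\K_{u'}$. If $u'_s\equiv0$, it is a multiple of a $C^{1,\mu}$ solution of the minimal surface system, which is smooth. Otherwise it has the expansions, provided that $Z\notin\mathcal E'$.

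At a branch point some piece has $u'_s\not\equiv0$. So the covering statement follows from the first paragraph of the proof of Theorem A, because $\gamma_{q'}\geq\gamma_q$ for $2\leq q'\leq q$.
\end{proof}

\begin{proof}[Proof of Theorem D]
We use Bellettini's sheeting theorem \cite{Bel}, as improved in \cite[Theorem 1.15]{Sta} and \cite{Luc2}. It states that if $V$ has bounded mass ratio in a cylinder, and sufficiently small height and tilt excess there, then in a smaller cylinder $V$ is the graph of a multi-valued $C^{1,\mu}$ function for some $\mu>0$. At a point of $\mathcal B$ these hypotheses hold at a suitable scale. Hence $\mathcal B$ is covered by countably many such graphs.

At $P\in\mathcal B$ all the sheets through $P$ are tangent. So they form one piece $u'$, whose number of sheets is the density at $P$. Also $u'_s$ does not vanish identically near the projection of $P$, since the support of $V$ is not smoothly embedded near $P$. Thus $\mathcal B$ lies in countably many sets $\{(Z,u'_a(Z)):Z\in\K_{u'}\}$ with $u'_s\not\equiv0$, and the result follows from the proofs of Theorems A and B.
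\end{proof}

\end{document}
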